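\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remarks}[section]
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\cA{\mathcal A}

\begin{document}
\title[Classification for Hardy-H\'enon systems]{Classification and singularities of solutions for Hardy-H\'enon elliptic systems on both sides of the critical hyperbola}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hardy-H\'enon system; Liouville-type theorem; Radial symmetry; Supercritical exponents; Isolated singularities}
\subjclass{primary 35J60, 35B53; secondary 35B06, 35B33}

\begin{abstract}
The system $-\Delta u=|x|^av^p$, $-\Delta v=|x|^bu^q$ is now known to have a positive solution in $\R^N$ exactly when it has a radial one. For $-2<a,b\le0$ we prove the stronger property that every positive solution is radial, with no condition at infinity and with an arbitrary singularity allowed at the origin. For $N=3$ this holds for all exponents. For $N\ge4$ it holds below and on the critical hyperbola and in a region above it. (The unweighted critical case was settled recently by other authors.) Off the hyperbola we then list all the solutions. In particular, every positive solution of $-\Delta u=u^p$ in $\R^3$ with $p>5$ is radial. As an application, we find the exact behavior of solutions near an isolated singularity.
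\end{abstract}
\maketitle

\section{Introduction}
This paper is about the positive solutions of the Hardy-H\'enon system
\begin{equation}\label{sys}
\begin{cases}
-\Delta u=|x|^av^p,\quad x\in\Omega,\\
-\Delta v=|x|^bu^q,\quad x\in\Omega,
\end{cases}
\end{equation}
in a domain $\Omega\subset\R^N$, with $N\ge3$, $p,q>0$ and $a,b>-2$. Solutions belong to $C^2(\Omega\setminus\{0\})\cap C(\Omega)$. Thus, when $\Omega=\R^N_*:=\R^N\setminus\{0\}$, nothing is required at the origin.

The Liouville property for \eqref{sys} is governed by the condition
\begin{equation}\label{sub}
\frac{N+a}{p+1}+\frac{N+b}{q+1}>N-2,
\end{equation}
in which equality defines the critical hyperbola. The radial case is due to Bidaut-V\'eron and Giacomini \cite{BVG10}.

\medskip
\noindent{\bf Proposition A.} {\it System \eqref{sys} has a positive radial solution in $\R^N$ if and only if \eqref{sub} fails.}
\medskip

Phan \cite{Pha12} conjectured that the word ``radial'' can be deleted. He proved this for bounded solutions when $N=3$ (see also \cite{FG14}), for all solutions when $N\le4$ and $a,b\le0$, and in part of the range \eqref{sub} in higher dimensions. His proofs build on those for $a=b=0$ in \cite{SZ96,PQS07,Sou09}. Li and Zhang \cite{LZ19} removed the boundedness assumption for $N=3$. The whole conjecture was proved in a recent preprint of OpenAI \cite{OAI26}.

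\medskip
\noindent{\bf Theorem B.} {\it If \eqref{sub} holds, then system \eqref{sys} has no positive solution in $\R^N$.}
\medskip

Fractional and polyharmonic versions are given in \cite{MW26,Le26}. By Proposition A, the range of nonexistence cannot be enlarged. One can, however, ask for a stronger conclusion, namely that \emph{every positive solution is radial}. This implies nonexistence under \eqref{sub}, and it still makes sense when \eqref{sub} fails or when the solution is singular at the origin. For the unweighted critical system it was obtained by Guo, Hu, Peng and Yuan \cite{GHPY26} and by Huang, Jiang, Zhou and Zhou \cite{HJZZ26}.

\medskip
\noindent{\bf Theorem C.} {\it Let $a=b=0$ and let $(p,q)$ lie on the critical hyperbola. Then every positive solution in $\R^N$ is obtained from the radial ground state by scaling and translation \cite{GHPY26}. Every positive solution in $\R^N_*$ with a nonremovable singularity is radial \cite{HJZZ26}.}
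\medskip

For the scalar equation $-\Delta u=u^p$, symmetry in $\R^N_*$ is classical when $p\le\frac{N+2}{N-2}$ \cite{CGS89}. For $\frac{N+2}{N-2}<p<\frac{N+1}{N-3}$ (that is, $p>5$ if $N=3$), Zou \cite{Zou95} proved that entire solutions are radial provided that $u\le C|x|^{-2/(p-1)}$. We are not aware of any classification of all positive entire solutions for a supercritical exponent, even in the scalar case. We obtain such a classification here, and we also treat singular solutions and the weighted critical case.

There are no positive entire solutions when $pq\le1$ (see \cite[Theorem A]{Pha12}). {\bf We assume throughout that $pq>1$ and, exchanging the equations if necessary, that $p\ge q$.} Set
\[
\alpha=\frac{2+a+p(2+b)}{pq-1},\qquad \beta=\frac{2+b+q(2+a)}{pq-1},\qquad \gamma=N-2-\alpha-\beta .
\]
Let $\alpha_0=\frac{2(p+1)}{pq-1}$ and $\beta_0=\frac{2(q+1)}{pq-1}$ be the values of $\alpha,\beta$ for $a=b=0$; these are the numbers called $\alpha,\beta$ in \cite{Pha12}. We have $p\beta=\alpha+2+a$ and $q\alpha=\beta+2+b$, so the system is invariant under the scaling
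\begin{equation}\label{scal}
(u,v)\mapsto\bigl(R^\alpha u(Rx),R^\beta v(Rx)\bigr),\qquad R>0.
\end{equation}
Condition \eqref{sub} means $\gamma<0$, and the critical hyperbola is $\gamma=0$. Our main result is the following. The case it leaves out is that of Theorem C.

\begin{theorem}\label{main}
Let $-2<a,b\le0$ and $(a,b,\gamma)\ne(0,0,0)$. When $N\ge4$, suppose also that $\gamma<1$ and that at least one of the conditions
\begin{align}
&\alpha_0+\beta_0>N-2,\label{H1}\\
&\alpha_0>N-3\label{H2}
\end{align}
holds. Then every positive solution of \eqref{sys} in $\R^N_*$ is radially symmetric about some point $x_0$. Moreover $x_0=0$, unless $a=b=0$ and the solution extends to a solution in $\R^N$.
\end{theorem}

It is derived from a criterion which is valid for all exponents.

\begin{theorem}\label{crit}
Let $-2<a,b\le0$. The conclusion of Theorem \ref{main} holds for every positive solution of \eqref{sys} in $\R^N_*$ such that
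\begin{equation}\label{oR}
\liminf_{R\to\infty}\frac{E(R)}{R}=0,\qquad E(R):=\int_{1<|x|<R}\bigl(|x|^bu^{q+1}+|x|^av^{p+1}\bigr)\,dx .
\end{equation}
\end{theorem}

It remains to list the radial solutions. A positive solution in $\R^N_*$ can exist only if
\begin{equation}\label{serrin}
\alpha':=N-2-\alpha>0,\qquad \beta':=N-2-\beta>0
\end{equation}
(see \cite{AS11} and the discussion of Theorem A in \cite{Pha12}). This condition is automatic if $\gamma\ge0$. Under \eqref{serrin} there is the homogeneous solution
\[
(u_*,v_*)=(A|x|^{-\alpha},B|x|^{-\beta}),\qquad\text{where }A,B>0,\quad B^p=\alpha\alpha'A,\quad A^q=\beta\beta'B .
\]

\begin{theorem}\label{rad}
Let $a,b>-2$ and $\gamma\ne0$, and assume \eqref{serrin}. Up to the scaling \eqref{scal}, system \eqref{sys} has exactly one positive radial solution $(U,V)$ in $\R^N_*$ other than $(u_*,v_*)$.

(i) If $\gamma>0$, then $(U,V)$ is continuous at the origin and $(r^\alpha U,r^\beta V)\to(A,B)$ as $r\to\infty$.

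(ii) If $\gamma<0$, then $(r^\alpha U,r^\beta V)$ tends to $(A,B)$ as $r\to0$ and to $(0,0)$ as $r\to\infty$.
\end{theorem}

For $\gamma\neq0$, Theorems \ref{main} and \ref{rad} together determine all positive solutions. We single out three consequences.

\begin{corollary}\label{cor}
Let $-2<a,b\le0$.

(i) If $N=3$ and \eqref{sub} fails, then system \eqref{sys} has exactly one positive solution in $\R^3$, up to scaling and, when $a=b=0$, translation. This solution is radial.

(ii) The same is true in every dimension if $\gamma=0$, or if $0<\gamma<1$ and \eqref{H1} or \eqref{H2} holds.

(iii) Assume \eqref{sub} and \eqref{serrin}. Then the positive solutions in $\R^N_*$ are $(u_*,v_*)$ and the rescalings of $(U,V)$. In particular, there is none with $\liminf_{x\to0}|x|^\alpha u(x)<A$.
\end{corollary}

\begin{remark}
(a) The proof of Theorem \ref{crit} cuts the superlevel sets of the right-hand sides into parallel segments. The attraction between two segments has the sign of the difference of their midpoints. This fact underlies the use of Brock's continuous Steiner symmetrization \cite{Bro00} in \cite{CHVY19}, and it was brought to system \eqref{sys} in \cite{OAI26}. The closest earlier argument is in \cite{GHPY26}. There the midpoint term is shown to vanish for bounded solutions with $E(R)=o(R)$, by means of a cancellation that occurs when $a=b=\gamma=0$. We use instead the balance of forces on the segments whose midpoints lie beyond a given hyperplane. This involves neither the exponents nor the size of the solution at the origin. For Steiner symmetrization of singular solutions of a scalar equation, see \cite{Yan26}.

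(b) Condition \eqref{H2} is the one used in \cite{Sou09,Pha12} below the hyperbola. For $a=b=0$ it also covers an open set of supercritical pairs in every dimension, because $(\alpha_0,\beta_0)$ can be any pair with $\alpha_0\ge\beta_0>0$. When $N\ge4$, $0<\gamma<1$ and both \eqref{H1} and \eqref{H2} fail, we prove symmetry only under \eqref{oR}.

(c) If $\gamma<1$, then \eqref{oR} holds whenever $u\le C|x|^{-\alpha}$ and $v\le C|x|^{-\beta}$ at infinity. So Theorem \ref{crit} extends Zou's theorem to systems. Condition \eqref{oR} cannot be weakened to $E(R)=O(R)$. Indeed, if $N\ge4$, $a=b=0$ and $\gamma=1$, the finite-energy ground state in $\R^{N-1}$ is a nonradial solution in $\R^N$ with $E(R)=O(R)$.

(d) Theorem \ref{main} does not extend to any $a=b>0$. Take $N=3$ and $p=q$ so large that $(p-1)\alpha(1-\alpha)=(2+a)(1-\alpha)>2$. Since $2$ is the first nonzero eigenvalue of $S^2$, constants do not minimize the Sobolev quotient of the equation $-\Delta_{S^2}w+\alpha(1-\alpha)w=w^p$ (cf.\ \cite{BVV91}). A minimizer gives the nonradial solution $u=v=|x|^{-\alpha}w(x/|x|)$.

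(e) The convergence in Theorem \ref{rad}(i) was known on and above the Joseph-Lundgren curve \cite{DK24}; compare also the open problems in \cite{BVG10}. Our reduction of the radial system to a planar flow follows an idea of Mallet-Paret and Smith \cite{MPS90}.

(f) Theorem B is used only in Lemma \ref{point}, and only when \eqref{H2} fails. It is therefore not needed for $N\le4$. Theorem C is used only for the case $a=b=\gamma=0$ of Corollary \ref{cor}.
\end{remark}

We next turn to local solutions. The classification allows us to replace the upper bounds of \cite[Theorem 1.3]{Pha12} by exact limits. For the scalar equation, results of this kind go back to Gidas and Spruck \cite{GS81}.

\begin{theorem}\label{sing}
Let $-2<a,b\le0$, $\gamma<1$ and $\gamma\ne0$, and assume \eqref{H1} and \eqref{serrin}.

(i) A positive solution of \eqref{sys} in $\{0<|x|<\rho\}$ either extends continuously to the origin or satisfies $(|x|^\alpha u,|x|^\beta v)\to(A,B)$ as $x\to0$.

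(ii) For a positive solution of \eqref{sys} in $\{|x|>\rho\}$, the pair $(|x|^\alpha u,|x|^\beta v)$ tends either to $(0,0)$ or to $(A,B)$ as $|x|\to\infty$.
\end{theorem}

For $a,b\le0$, the hypotheses hold in particular in the whole range given by \eqref{sub} and \eqref{serrin}.

Section 2 collects the inequalities and identities that we need. Theorem \ref{crit} is proved in Section 3 and Theorem \ref{main} in Section 4. Section 5 contains the proofs of Theorem \ref{rad} and Corollary \ref{cor}, and Section 6 that of Theorem \ref{sing}. The proof of a standard lemma is deferred to the Appendix.

\section{Preliminaries}
We write $B_R=\{|x|<R\}$, and $K(x)=c_N|x|^{2-N}$ denotes the fundamental solution of $-\Delta$. For a solution $(u,v)$ we put
\[
f=|x|^av^p,\qquad g=|x|^bu^q .
\]
In estimates for solutions, the positive constants $c,C$ depend only on $N,p,q,a,b$. Constants with a subscript may also depend on the solution.

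\subsection{Two functional inequalities}
Let $[w]_{k,r}$ be the norm of $|w|+|\nabla w|+|D^2w|$ in $L^k(\partial B_r)$. For $0\le h\le1/2$, let $D_h=\{1-h<|x|<2+h\}$.

\begin{lemma}[Products on a sphere]\label{sphere}
Let $1<k,m<\infty$ and $\frac1k+\frac1m<1+\frac2{N-1}$. If $w,z\in C^2(\R^N_*)$, $\frac12\le r\le3$ and $i+j\le2$, then
\[
\int_{\partial B_r}|D^iw|\,|D^jz|\le C(N,k,m)\,[w]_{k,r}\,[z]_{m,r}.
\]
\end{lemma}

\begin{proof}
By the Sobolev and H\"older inequalities on $\partial B_r$, it suffices to check that
\[
\Bigl(\frac1k-\frac{2-i}{N-1}\Bigr)_++\Bigl(\frac1m-\frac{2-j}{N-1}\Bigr)_+<1 .
\]
This follows from the hypothesis if both terms are positive, and from $k,m>1$ otherwise.
\end{proof}

\begin{lemma}[Interior estimate]\label{CZ}
If $1<k<\infty$, $0\le h<h'\le1/2$ and $w\in C^2(\R^N_*)$, then
\[
\|w\|_{W^{2,k}(D_h)}\le C(N,k)\,(h'-h)^{-N-2}\bigl(\|\Delta w\|_{L^k(D_{h'})}+\|w\|_{L^1(D_{h'})}\bigr).
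\]
\end{lemma}

To see this, write $w$ in $D_{h'}$ as a Newton potential plus a harmonic function. Apply the Calder\'on-Zygmund inequality to the first and the interior derivative estimates to the second.

\subsection{Representation, basic estimates and identities}
The next lemma is proved in the Appendix.

\begin{lemma}\label{rep}
Let $(u,v)$ be a positive solution of \eqref{sys} in $\R^N_*$. Then $u,v,f,g\in L^1_{loc}(\R^N)$, and there are $c_1,c_2\ge0$ such that
\begin{equation}\label{newton}
u=K*f+c_1K,\qquad v=K*g+c_2K\qquad\text{in }\R^N_*.
\end{equation}
Moreover, for all $R>0$,
\begin{equation}\label{mass}
\int\limits_{B_{3R}\setminus B_{R/2}}(f+R^{-2}u)\le CR^{N-2-\alpha},\qquad
\int\limits_{B_{3R}\setminus B_{R/2}}(g+R^{-2}v)\le CR^{N-2-\beta}.
\end{equation}
\end{lemma}

We use the Rellich-Pohozaev identity in its pointwise form, which is checked by differentiation (cf.\ \cite[Lemma 2.6]{Pha12}).

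\begin{lemma}[Rellich-Pohozaev identity]\label{poho}
Set
\[
\kappa=\frac{N+a}{p+1}+\frac{N+b}{q+1}-(N-2)=-\frac{(pq-1)\gamma}{(p+1)(q+1)},
\]
and let $a_1=\frac{N+a}{p+1}-\frac\kappa2$, $a_2=\frac{N+b}{q+1}-\frac\kappa2$. For a positive solution of \eqref{sys}, the field
\[
\mathcal P=(x\cdot\nabla u+a_2u)\nabla v+(x\cdot\nabla v+a_1v)\nabla u+\Bigl(\frac{vf}{p+1}+\frac{ug}{q+1}-\nabla u\cdot\nabla v\Bigr)x
\]
satisfies $\operatorname{div}\mathcal P=\frac\kappa2(ug+vf)$ for $x\ne0$.
\end{lemma}

\begin{lemma}\label{point}
Assume \eqref{H1}. Every positive solution of \eqref{sys} in $\{0<|x|<\rho\}$ (resp.\ in $\{|x|>\rho\}$, $\rho\ge0$) satisfies
\[
u(x)\le C|x|^{-\alpha},\qquad v(x)\le C|x|^{-\beta}
\]
for $0<|x|<\rho/2$ (resp.\ for $|x|>2\rho$).
\end{lemma}

This is \cite[Theorem 1.3]{Pha12}, where \eqref{H2} is also assumed. That assumption enters the proof only at the end of \cite[Lemma 4.1]{Pha12}, to exclude positive entire solutions of the system with $a=b=0$. Theorem B excludes them under \eqref{H1} alone.

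\section{Proof of Theorem \ref{crit}}
Fix a unit vector $\omega$. Choose coordinates $x=(s,z)\in\R\times\R^{N-1}$ with $s=x\cdot\omega$. Only lines with $z\ne0$ will be considered.

\medskip
\noindent{\bf Step 1:} {\it Decomposition into segments.}
For $z\ne0$ and $t>0$, a \emph{$g$-segment of level $t$} is a connected component $I$ of the set $\{g>t\}\cap(\R\times\{z\})$. We define $f$-segments $J$ in the same way.

For almost every $z$, all these segments are bounded. Otherwise one of the functions, say $g$, has a positive lower limit as $s\to+\infty$, or as $s\to-\infty$, for a set of $z$ of positive measure. Then $g$ is bounded below by a positive constant on a half-cylinder whose base is bounded and has positive measure. Since $b\le0$, we have $ug\ge g^{1+1/q}$ for $|x|\ge1$. Hence $\liminf E(R)/R>0$, contrary to \eqref{oR}.

Let $\mu$ be the measure on bounded $g$-segments obtained by summing over the components and integrating in $dz\,dt$. Equivalently, $\mu$ is the image of $|I|^{-1}dx\,dt$ under the map which sends $(x,t)$, $0<t<g(x)$, to the segment $I$ of level $t$ through $x$. The endpoints are semicontinuous in $(x,t)$, so this map is measurable. Let $\nu$ be the corresponding measure for $f$. For Borel functions $h\ge0$,
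\begin{equation}\label{cake}
\int\Bigl(\int_Ih\Bigr)d\mu(I)=\int_{\R^N}hg\,dx,\qquad \int\Bigl(\int_Jh\Bigr)d\nu(J)=\int_{\R^N}hf\,dx,
\end{equation}
where integrals over segments are taken with respect to length.

Denote the left and right endpoints of $I$ by $x_I^-,x_I^+$, and those of $J$ by $y_J^-,y_J^+$. Let $m_I,m_J$ be the $s$-coordinates of the midpoints. By the one-dimensional area formula, for every compact $Q\subset\R^N_*$,
\begin{equation}\label{finite}
\mu\{I:x_I^+\in Q\}\le\int_Q|\partial_sg|<\infty,\qquad \nu\{J:y_J^+\in Q\}\le\int_Q|\partial_sf|<\infty .
\end{equation}
In particular $\mu$ and $\nu$ are $\sigma$-finite.

\medskip
\noindent{\bf Step 2:} {\it The force between two segments.}
For almost every pair $(I,J)$, the two segments lie on distinct lines $z=z_I$ and $z=z_J$. For such a pair, set
\[
W(I,J)=\int_I\int_JK(x-y),\qquad F(I,J)=-\int_I\int_J(\partial_sK)(x-y),
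\]
where $x\in I$ and $y\in J$. Integrating in $x$ or in $y$, we get
\begin{equation}\label{ends}
F=\int_J\bigl[K(x_I^--y)-K(x_I^+-y)\bigr]=\int_I\bigl[K(x-y_J^+)-K(x-y_J^-)\bigr].
\end{equation}
We also have (cf.\ \cite{CHVY19,OAI26})
\begin{equation}\label{sign}
\operatorname{sign}F(I,J)=\operatorname{sign}(m_I-m_J).
\end{equation}
Indeed, let $m=m_I-m_J$, and let $\Theta$ be the convolution of the indicator functions of two centered intervals of lengths $|I|$ and $|J|$. It is even, compactly supported and nonincreasing on $[0,\infty)$. The function $k(s)=-\partial_sK(s,z_I-z_J)$ is odd, and positive for $s>0$. Hence
\[
F=\int_0^\infty k(s)\bigl[\Theta(s-m)-\Theta(s+m)\bigr]ds .
\]
The bracket is odd in $m$. For $m>0$ it is nonnegative and not identically zero. This proves \eqref{sign}.

Now let $m_I>0$, so that $|x_I^-|<|x_I^+|$. Since $g(x_I^-)=g(x_I^+)$ and $b\le0$, we have $u(x_I^-)\le u(x_I^+)$. By \eqref{newton}, \eqref{cake} and \eqref{ends}, we obtain $\int|F|\,d\nu(J)\le2u(x_I^+)$ and
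\begin{equation}\label{balI}
\int F(I,J)\,d\nu(J)=u(x_I^-)-u(x_I^+)-c_1\bigl[K(x_I^-)-K(x_I^+)\bigr]\le0 .
\end{equation}
In the same way, if $m_J>0$, then $\int|F|\,d\mu(I)\le2v(y_J^+)$ and
\begin{equation}\label{balJ}
\int F(I,J)\,d\mu(I)=v(y_J^+)-v(y_J^-)+c_2\bigl[K(y_J^-)-K(y_J^+)\bigr]\ge0 .
\end{equation}
Inequality \eqref{balI} is strict unless $b=c_1=0$, and \eqref{balJ} is strict unless $a=c_2=0$.

\medskip
\noindent{\bf Step 3:} {\it Localized balance of forces.}
Fix $\lambda>0$ and let $R>1$. For a segment $S$ of either kind, put
\[
\rho_S=\sup_{x\in S}|x|,\qquad \chi_S=\min\{1,(2-\rho_S/R)_+\},\qquad \psi_S=\chi_S\mathbf 1_{\{m_S>\lambda\}}.
\]
If $\psi_S\ne0$, the right endpoint of $S$ lies in the compact set $\{s\ge\lambda,\ |x|\le2R\}\subset\R^N_*$. By \eqref{finite} and Step 2, the functions $\psi_IF$ and $\psi_JF$ are therefore integrable for $\mu\otimes\nu$. From \eqref{balI} and \eqref{balJ} we get
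\[
\iint(\psi_I-\psi_J)F\,d\mu\,d\nu\le0 .
\]
In view of \eqref{sign}, this gives
\begin{equation}\label{flux}
\iint\limits_{m_J\le\lambda<m_I}\chi_I|F|+\iint\limits_{m_I\le\lambda<m_J}\chi_J|F|\ \le\ T(R):=\iint\limits_{m_I,\,m_J>\lambda}|\chi_I-\chi_J|\,|F| .
\end{equation}

\medskip
\noindent{\bf Step 4:} {\it Estimate of $T(R)$.}
We claim that
\begin{equation}\label{TR}
T(R)\le CR^{-1}\bigl(E(3R)+C_\lambda\bigr),
\end{equation}
with $C_\lambda$ independent of $R$. Set $U_I=\int_{I\cap B_{3R}}u$ and $V_J=\int_{J\cap B_{3R}}v$. A segment $S$ with $m_S>\lambda$ which meets $B_1$ also meets the shell $\min(\lambda,1)\le|x|\le1$. Its level is thus at most the maximum $M_\lambda$ of $f+g$ on this shell. Hence
\begin{equation}\label{UV}
\int_{m_I>\lambda}U_I\,d\mu+\int_{m_J>\lambda}V_J\,d\nu\le E(3R)+M_\lambda\int_{B_1}(u+v)=:E(3R)+C_\lambda .
\end{equation}

The two kinds of segments play the same role, so it suffices to treat the pairs with $\rho_I<\rho_J$. We may assume $\rho_I<2R$, since otherwise $\chi_I=\chi_J=0$. Then
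\[
|\chi_I-\chi_J|\le\delta/R,\qquad\text{where }\delta=\min(\rho_J-\rho_I,R).
\]
We show that
\begin{equation}\label{key}
\delta\,|F(I,J)|\le CW(I,J)+C\sum_{y^*\in\{y_J^-,y_J^+\}}\frac{V_J}{v(y^*)}\int_IK(x-y^*).
\end{equation}
If $\operatorname{dist}(I,J)\ge\delta/2$, this follows from $|\nabla K(x)|=(N-2)K(x)/|x|$.

Suppose that $\operatorname{dist}(I,J)<\delta/2$. Then $J$ has a point with $|y|<\rho_I+\delta/2$, while $\rho_J\ge\rho_I+\delta$. Therefore the set
\[
J'=\{y\in J:\ \rho_I+\delta/2<|y|<\rho_I+\delta\}\subset B_{3R}
\]
has length at least $\delta/2$. By \eqref{ends}, it is enough to bound $\delta\int_IK(x-y^*)$ for each endpoint $y^*$ of $J$.

{\it Case 1: $|y^*|\ge3R$.} For $x\in I$ and $y\in J'$ we have $|x-y^*|\ge R\ge|x-y|/5$. So $K(x-y^*)\le CK(x-y)$. Integration over $I\times J'$ gives $\delta\int_IK(x-y^*)\le CW(I,J)$.

{\it Case 2: $|y^*|<3R$.} Since $\rho_I+\delta\ge\min(\rho_J,R)$, we have for $y\in J'$
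\[
|y^*|\le\min(\rho_J,3R)\le3(\rho_I+\delta)\le6|y| .
\]
Together with $f(y^*)<f(y)$ and $a\le0$, this gives $v(y^*)\le Cv(y)$. Integration over $J'$ yields $\delta\le CV_J/v(y^*)$.

This proves \eqref{key}. By \eqref{newton} and \eqref{cake},
\[
\int W(I,J)\,d\nu(J)\le\int_Iu=U_I,\qquad \int\Bigl(\int_IK(x-y^*)\Bigr)d\mu(I)\le v(y^*).
\]
We integrate \eqref{key} over the pairs under consideration and use \eqref{UV}. This gives \eqref{TR}.

\medskip
\noindent{\bf Step 5:} {\it Symmetry in the direction $\omega$.}
By \eqref{oR} and \eqref{TR}, $T(R)\to0$ along a sequence $R\to\infty$. Since $\chi_S$ increases to $1$, it follows from \eqref{flux} and \eqref{sign} that
\[
\mu\{m_I>\lambda\}\,\nu\{m_J\le\lambda\}=\mu\{m_I\le\lambda\}\,\nu\{m_J>\lambda\}=0 .
\]
Both measures are nonzero. So, for each $\lambda>0$, either almost all midpoints of both kinds exceed $\lambda$, or almost none does. Consequently, either almost all midpoints are $\le0$, or almost all are equal to one positive number.

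We apply the same conclusion to $-\omega$. In all cases, there is a number $\lambda(\omega)$ such that $m_I=m_J=\lambda(\omega)$ for almost all $I$ and $J$. By continuity, $f$ and $g$ are symmetric with respect to the hyperplane $H_\omega=\{x\cdot\omega=\lambda(\omega)\}$.

\medskip
\noindent{\bf Step 6:} {\it Conclusion.}
Let $x_0$ be the common point of the hyperplanes $H_\omega$ for $N$ orthogonal directions. Then $g$ is invariant under $x\mapsto2x_0-x$. If some $H_\omega$ did not contain $x_0$, then $g$ would have two parallel hyperplanes of symmetry. It would be periodic in the direction $\omega$, which contradicts Step 1. Hence $f$ and $g$ are radial about $x_0$.

If $x_0=0$, we are done. Otherwise take $\omega=x_0/|x_0|$. Almost all midpoints equal $|x_0|>0$, so $F=0$ almost everywhere, and equality holds in \eqref{balI} and \eqref{balJ}. Thus $a=b=c_1=c_2=0$, and $u,v$ are radial about $x_0$. They are bounded near $2x_0$, hence near $0$, and the singularity is removable. \qed

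\section{Proof of Theorem \ref{main}}
The main point is the following estimate, in which the signs of $a$, $b$ and $\gamma$ play no role.

\begin{proposition}\label{energy}
Let $a,b>-2$. Assume either \eqref{H1}, or \eqref{H2} and $\gamma\ne0$. Then every positive solution of \eqref{sys} in $\R^N_*$ satisfies
\[
\int_{B_{2R}\setminus B_R}(ug+vf)\,dx\le CR^\gamma,\qquad R>0.
\]
\end{proposition}

\begin{proof}
Under \eqref{H1} this follows from Lemma \ref{point}. Assume \eqref{H2} and $\gamma\ne0$. By scaling we may take $R=1$. We use a local form of the feedback argument of \cite{SZ96,Sou09}; see \cite{LZ19,CH19} for related work on energy estimates below the hyperbola. Set
\[
\Phi(h)=1+\int_{D_h}(ug+vf)\,dx,\qquad 0\le h\le1/2 .
\]

\noindent{\bf Step 1:} {\it Choice of exponents.}
By \eqref{H2},
\[
\frac1{p(q+1)}+\frac1{q+1}=\frac{\alpha_0}{\alpha_0+2}>\frac{N-3}{N-1}.
\]
So we can fix $\sigma$ with $0<\sigma<\frac1{p(q+1)}$ and $\sigma+\frac1{q+1}>\frac{N-3}{N-1}$. Then $k=\frac1{1-\sigma}$ and $m=\frac{q+1}q$ satisfy the hypothesis of Lemma \ref{sphere}, and
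\[
\theta:=p\sigma+\frac q{q+1}<1 .
\]
Since $pq>1$, we also have $(p+1)\sigma<1$. We interpolate $f$ between $L^1$ and $L^{(p+1)/p}$ and use \eqref{mass}. This gives the first of the bounds
\begin{equation}\label{fg}
\|f\|_{L^k(D_h)}\le C\Phi(h)^{p\sigma},\qquad \|g\|_{L^m(D_h)}\le C\Phi(h)^{q/(q+1)},
\end{equation}
and the second is immediate.

\medskip
\noindent{\bf Step 2:} {\it Choice of spheres.}
Let $0\le h<h'\le1/2$ and $\ell=(h'-h)/2$. Apply Lemma \ref{CZ} on $D_{h+\ell}\subset D_{h'}$, together with \eqref{mass}, \eqref{fg} and Chebyshev's inequality in the radial variable. We find $r_1\in(1-h-\ell,1-h)$ and $r_2\in(2+h,2+h+\ell)$ such that
\[
[u]_{k,r_i}\le C\ell^{-N-3}\Phi(h')^{p\sigma},\qquad [v]_{m,r_i}\le C\ell^{-N-3}\Phi(h')^{q/(q+1)},\qquad i=1,2 .
\]

\medskip
\noindent{\bf Step 3:} {\it Feedback.}
Since $vf=-v\Delta u$ and $ug=-u\Delta v$, we have $|\mathcal P|\le C\sum_{i+j\le2}|D^iu||D^jv|$ in $D_{1/2}$. We integrate the identity of Lemma \ref{poho} over $\{r_1<|x|<r_2\}$. As $\kappa\ne0$, Lemma \ref{sphere} gives
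\[
\Phi(h)\le C(h'-h)^{-2N-6}\,\Phi(h')^\theta .
\]
With $h_j=(1-2^{-j})/2$ we get $\log\Phi(h_j)\le C(j+1)+\theta\log\Phi(h_{j+1})$. Since $\Phi(1/2)$ is finite, iteration yields $\log\Phi(0)\le C\sum_{j\ge0}(j+1)\theta^j<\infty$.
\end{proof}

{\it Proof of Theorem \ref{main}.}
If $N=3$, then \eqref{H2} and $\gamma<1$ hold automatically. If $\gamma=0$, then $(a,b)\ne(0,0)$, so $\alpha_0+\beta_0>\alpha+\beta=N-2$ and \eqref{H1} holds. Proposition \ref{energy} therefore applies in all cases. Summing over dyadic annuli and using $\gamma<1$, we get $E(R)=o(R)$. The result follows from Theorem \ref{crit}. \qed

\section{Proof of Theorem \ref{rad}}
Steps 1 and 2 are also valid for $\gamma=0$.

\medskip
\noindent{\bf Step 1:} {\it Preparations.}
For a positive radial solution in $\R^N_*$, put $t=\log r$ and
\begin{equation}\label{EF}
X(t)=\bigl(r^\alpha u,\ -r^{\alpha+1}u_r,\ r^\beta v,\ -r^{\beta+1}v_r\bigr).
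\end{equation}
By \eqref{newton} and Newton's theorem, $0<-ru_r\le(N-2)u$, and likewise for $v$. With \eqref{mass}, this shows that $X$ is positive and bounded. It solves the case $\Lambda=0$ of the system
\begin{equation}\label{ode}
\begin{aligned}
\dot X_1&=\alpha X_1-X_2,&\qquad \dot X_2&=-\alpha'X_2+X_3^p+\Lambda,\\
\dot X_3&=\beta X_3-X_4,&\qquad \dot X_4&=-\beta'X_4+X_1^q+\Lambda .
\end{aligned}
\end{equation}
Conversely, positive solutions of \eqref{ode} on $\R$ with $\Lambda=0$ give radial solutions of \eqref{sys}, and time translation corresponds to \eqref{scal}. Positive values of $\Lambda$ will be used only in Step 6.

For $\Lambda\ge0$, let $\cA_\Lambda$ be the union of the orbits of all bounded solutions $X:\R\to[0,\infty)^4$ of \eqref{ode}. Such a solution satisfies
\[
X_1(t)=\int_t^\infty e^{\alpha(t-s)}X_2(s)\,ds,\qquad X_2(t)=\int_{-\infty}^te^{-\alpha'(t-s)}\bigl(X_3^p(s)+\Lambda\bigr)ds,
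\]
and similarly for $X_3,X_4$. So either $X\equiv0$, or all its components are positive. Also $X_2\le(N-2)X_1$, $X_4\le(N-2)X_3$, and
\begin{equation}\label{conv}
X_1=G_1*(X_3^p+\Lambda),\qquad X_3=G_2*(X_1^q+\Lambda),
\end{equation}
where $(N-2)G_1=\min(e^{\alpha t},e^{-\alpha't})$ and $(N-2)G_2=\min(e^{\beta t},e^{-\beta't})$.

The inequality $G_i(t+s)\le e^{(N-2)|s|}G_i(t)$ passes to $X_1$ and $X_3$. Hence \eqref{conv} gives $X_1\ge cX_3^p$ and $X_3\ge cX_1^q$. As $pq>1$, we deduce
\begin{equation}\label{box}
\cA_\Lambda\subset[c\Lambda,C]^4,
\end{equation}
with constants independent of $\Lambda$. By Ascoli's theorem, $\cA:=\cA_0$ is compact. Exactly one solution contained in $\cA$ passes through each of its points, so \eqref{ode} defines a continuous flow on $\cA$. The equilibria are $0$ and $X^*=(A,\alpha A,B,\beta B)$.

\medskip
\noindent{\bf Step 2:} {\it A comparison property.}

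\begin{lemma}\label{cone}
Let $\xi$ be the difference of two distinct solutions in $\cA$, or the derivative of a nonconstant one. Then at each time we have $\xi_1\xi_3>0$ or $\xi_2\xi_4>0$.
\end{lemma}

\begin{proof}
The function $Y=(\xi_1,-\xi_2,-\xi_3,\xi_4)$ is bounded, never vanishes, and solves
\[
\dot Y_1=\alpha Y_1+Y_2,\quad \dot Y_2=-\alpha'Y_2+PY_3,\quad \dot Y_3=\beta Y_3+Y_4,\quad \dot Y_4=-\beta'Y_4+QY_1,
\]
with continuous coefficients $P,Q>0$. Suppose that the conclusion fails, say at $t=0$. Changing the sign of $Y$ if necessary, we have $Y_1(0),Y_3(0)\ge0$ and $Y_2(0)Y_4(0)\ge0$.

If $Y_2(0),Y_4(0)\ge0$, then all components are positive for $t>0$, since the system is cooperative and irreducible. Then $\dot Y_1\ge\alpha Y_1>0$, and $Y$ is unbounded.

If $Y_2(0),Y_4(0)\le0$, consider $\tilde Y(t)=(Y_1,-Y_2,Y_3,-Y_4)(-t)$. It solves the same system with the signs of the diagonal terms reversed. So it is positive for $t>0$, and $\frac d{dt}\tilde Y_2\ge\alpha'\tilde Y_2>0$. Again $Y$ is unbounded.
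\end{proof}

It follows that for each $\tau\in[0,1]$ the linear map
\[
L_\tau X=\bigl((1-\tau)X_2+\tau X_4,\ (1-\tau)X_3+\tau X_1\bigr)\in\R^2
\]
is injective on $\cA$, and that $L_\tau\dot X\ne0$ along nonconstant solutions in $\cA$.

\medskip
\noindent{\bf Step 3:} {\it Behavior near the equilibria.}
Since $\alpha'-\beta=\beta'-\alpha=\gamma$, the eigenvalues $\zeta$ of the linearization at $X^*$ are given by
\[
(\alpha\beta'-w)(\beta\alpha'-w)=pq\,\alpha\alpha'\beta\beta',\qquad w=\zeta^2+\gamma\zeta .
\]
The equation for $w$ has roots $w_-<0$ and $w_+>\max(\alpha\beta',\beta\alpha')$. The root $w_+$ gives one positive and one negative eigenvalue. The root $w_-$ gives two eigenvalues whose real parts have the sign of $-\gamma$. Thus $X^*$ is hyperbolic, and every half-orbit tending to $X^*$ has finite length.

The same is true at $0$. Suppose that $X(t)\to0$ as $t\to+\infty$; the case $t\to-\infty$ is identical. Let $M_i(T)=\sup_{t\ge T}X_i$. By \eqref{conv},
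\[
M_1(2T)\le C\bigl(M_3(T)^p+e^{-cT}\bigr),\qquad M_3(2T)\le C\bigl(M_1(T)^q+e^{-cT}\bigr).
\]
Hence $M_1(4T)\le C(M_1(T)^{pq}+e^{-cT})$, with a smaller $c$. Since $M_1\to0$ and $pq>1$, the function $M_1$ decays faster than any power of $T$. So do $X$ and $\dot X$, and the length is finite.

\medskip
\noindent{\bf Step 4:} {\it Absence of invariant closed curves.}
The function
\[
\mathcal H(X)=\frac{X_3^{p+1}}{p+1}+\frac{X_1^{q+1}}{q+1}+X_2X_4-\beta X_2X_3-\alpha X_1X_4
\]
satisfies, along solutions,
\begin{equation}\label{dH}
\frac d{dt}\mathcal H(X)=\gamma\,\bigl(X_2\dot X_3+X_4\dot X_1\bigr).
\end{equation}
Suppose that $\cA$ contains a nonconstant periodic orbit, a homoclinic orbit, or two distinct heteroclinic orbits. In each case the closure is a Jordan curve $\mathcal C$, which is rectifiable by Step 3. Fix an orientation of $\mathcal C$; it need not agree with that of the flow.

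By Step 2, each $L_\tau\mathcal C$ is a rectifiable Jordan curve in the plane. Its signed area $S(\tau)$ is therefore nonzero. Since $S$ is a polynomial in $\tau$, the numbers
\[
S(0)=\oint_{\mathcal C}X_2\,dX_3\qquad\text{and}\qquad S(1)=\oint_{\mathcal C}X_4\,dX_1
\]
have the same sign. But \eqref{dH} gives $\gamma(S(0)+S(1))=\oint_{\mathcal C}d\mathcal H=0$, a contradiction.

\medskip
\noindent{\bf Step 5:} {\it Structure of $\cA$.}
Let $\Gamma$ consist of $0$, $X^*$ and the heteroclinic orbit, if there is one.

\begin{lemma}\label{limit}
Let $Z$ be a continuous curve in $\R^4$. Suppose that every sequence $Z(t_j+\cdot)$ with $t_j\to+\infty$ has a subsequence converging locally uniformly to a solution contained in $\Gamma$. Then $Z(t)$ tends to an equilibrium as $t\to+\infty$. The same holds at $-\infty$.
\end{lemma}

\begin{proof}
Take a continuous function $\varphi$ on $\R^4$ which has the values $0$ and $1$ at the two equilibria and increases strictly along the heteroclinic orbit. Fix $\eta\in(0,1)$. By compactness, for large $t$ the inequality $\varphi(Z(t))\ge\eta$ implies $\varphi(Z)>\eta$ on $[t+1,t+2]$, and hence on $[t+1,\infty)$. As $\eta$ is arbitrary, $\varphi(Z(t))$ converges. Since $\varphi$ is injective on $\Gamma$, the curve $Z$ converges, and its limit is a constant solution. At $-\infty$ we reverse time and use $1-\varphi$.
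\end{proof}

By Step 2, $L_0$ conjugates the flow on $\cA$ to a flow on a compact subset of the plane. The orbits of this flow are integral curves of a continuous vector field, which vanishes only at the two equilibria. This is all that the Poincar\'e-Bendixson argument requires (see \cite[Chapter VII]{Har64}): a limit set meets a short transversal at most once, so an orbit contained in a limit set is either periodic or tends to equilibria in both time directions.

By Step 4, every limit set is thus contained in $\Gamma$. By Lemma \ref{limit}, every orbit in $\cA$ tends to equilibria in both time directions. Using Step 4 again, we conclude that $\cA=\Gamma$.

\medskip
\noindent{\bf Step 6:} {\it Existence and direction of the heteroclinic orbit.}
Let $\gamma>0$. The solution given by Proposition A yields a nonconstant orbit which tends to $0$ as $t\to-\infty$. This must be the heteroclinic orbit, and the theorem follows in this case.

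Let $\gamma<0$. We use the continuation and sum properties of the Conley index \cite{Con78}. By \eqref{box}, for $\Lambda$ in a compact subinterval of $(0,\infty)$, the sets $\cA_\Lambda$ have a common isolating neighborhood in $(0,\infty)^4$, where the vector field is smooth. They are empty for large $\Lambda$. So $\cA_\Lambda$ has trivial index for every $\Lambda>0$.

Suppose that $\cA=\{0,X^*\}$. By \eqref{box} and Ascoli's theorem, for small $\Lambda>0$ the set $\cA_\Lambda$ is the disjoint union of two isolated invariant sets, one near $0$ and one near $X^*$. The second continues to the hyperbolic equilibrium $X^*$, so its index is a pointed sphere. The index of the union is then nontrivial, a contradiction. Hence the heteroclinic orbit exists.

Finally, by Step 3, the stable manifold of $X^*$ is a curve. Its eigenvalue $\zeta<0$ satisfies $(\beta-\zeta)(\alpha'+\zeta)=\beta\alpha'-w_+<0$. The eigenvector $\xi$ satisfies
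\[
\xi_2=(\alpha-\zeta)\xi_1,\qquad pB^{p-1}\xi_3=(\alpha'+\zeta)\xi_2,\qquad \xi_4=(\beta-\zeta)\xi_3,
\]
so that $\xi_1\xi_3<0$ and $\xi_2\xi_4<0$. By Lemma \ref{cone} applied to $X-X^*$, no nonconstant orbit in $\cA$ can tend to $X^*$ as $t\to+\infty$. The heteroclinic orbit therefore runs from $X^*$ to $0$, which proves (ii). \qed

\medskip
{\it Proof of Corollary \ref{cor}.}
In (i) and (ii), existence is Proposition A, and the case $a=b=\gamma=0$ is Theorem C. In the other cases every solution is radial by Theorem \ref{main}. For $\gamma>0$, uniqueness follows from Theorem \ref{rad}.

For $\gamma=0$, take two radial solutions in $\R^N$ and rescale one so that $u(0)=\tilde u(0)$. We use the formula $-r^{N-1}u_r=\int_0^rs^{N-1+a}v^p\,ds$ and its analogue for $v$. If $v(0)>\tilde v(0)$, they show that $\xi=X-\tilde X$ has the signs $(-,+,+,-)$ for small $r$, contrary to Lemma \ref{cone}. By symmetry, $v(0)=\tilde v(0)$. Since $a,b>-2$, the usual contraction argument near $r=0$ shows that the two solutions coincide.

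In (iii) we have $\alpha_0+\beta_0\ge\alpha+\beta>N-2$, so Theorem \ref{main} applies. Proposition A forces $x_0=0$, and we conclude by Theorem \ref{rad}. \qed

\section{Application: behavior at a singularity and at infinity}
{\it Proof of Theorem \ref{sing}.}

\smallskip
\noindent{\bf Step 1:} {\it Existence of the limit.}
Consider the rescalings \eqref{scal}, with $R\to0$ in case (i) and $R\to\infty$ in case (ii). By Lemma \ref{point} and elliptic estimates, every sequence of them has a subsequence converging in $C^2_{loc}(\R^N_*)$ to a nonnegative solution. By the strong maximum principle, the limit is zero or positive.

A positive limit is radial by Theorem \ref{main}. Its center is the origin: if $a=b=0$, then \eqref{H1} and Proposition A exclude radial entire solutions. Hence every limit corresponds, through \eqref{EF}, to a solution contained in $\cA=\Gamma$.

Define $Z(t)$ by \eqref{EF}, with $u,v$ replaced by their spherical means. By Lemma \ref{limit}, $Z$ tends to $0$ or to $X^*$. Since all the limits of the rescalings are radial, they are all equal to $(0,0)$ or all equal to $(u_*,v_*)$. Thus $(|x|^\alpha u,|x|^\beta v)$ tends to $(0,0)$ or to $(A,B)$.

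\medskip
\noindent{\bf Step 2:} {\it Removability.}
Suppose that the limit in (i) is $(0,0)$. Given $\eps>0$, choose $r<\min(1,\rho)$ such that $|x|^\alpha u\le\eps$ in $B_r\setminus\{0\}$. Recall that
\begin{equation}\label{power}
K*|x|^{-s-2}=\frac{|x|^{-s}}{s(N-2-s)},\qquad 0<s<N-2 .
\end{equation}
The functions $u-K*(f\mathbf 1_{B_r})$ and $v-K*(g\mathbf 1_{B_r})$ are harmonic in $B_r\setminus\{0\}$. They are $o(|x|^{2-N})$ by \eqref{serrin} and \eqref{power}. So they extend to bounded harmonic functions in $B_r$.

Fix $\sigma\in(0,\alpha)$ with $b-q(\alpha-\sigma)>-2$, and note that $\sigma<p\beta$. For $\delta>0$, put
\[
\psi=\delta+|x|^\sigma,\qquad M=\sup_{0<|x|<r}\frac{|x|^\alpha u}{\psi}<\infty .
\]
Then $g\le\eps^{q-1/p}|x|^{-\beta-2}(M\psi)^{1/p}$ in $B_r\setminus\{0\}$. We apply \eqref{power} with $s=\beta$ and $s=\beta-\sigma/p$, and then with $s=\alpha$ and $s=\alpha-\sigma$. Since $a>-2$, we obtain in turn
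\[
v\le C\eps^{q-1/p}|x|^{-\beta}(M\psi)^{1/p}+C_r,\qquad u\le C\eps^{pq-1}M|x|^{-\alpha}\psi+C_r,
\]
with $C_r$ independent of $\delta$. Hence $M\le C\eps^{pq-1}M+C_r$. We fix $\eps$ small and let $\delta\to0$. This gives $u=O(|x|^{\sigma-\alpha})$.

By the choice of $\sigma$, we have $g\in L^k(B_r)$ for some $k>N/2$. So $v$ is continuous at the origin. Then $f=O(|x|^a)$, and $u$ is continuous there for the same reason. \qed

\section{Appendix}
{\it Proof of Lemma \ref{rep}.}
We follow the argument of \cite{AS11} and \cite[Lemma 2.4]{Pha12}. A positive superharmonic function in $\R^N_*$ extends to a superharmonic function in $\R^N$. The Riesz decomposition theorem then gives the local integrability, and it gives \eqref{newton} up to nonnegative additive constants.

Let $D=B_{3R}\setminus B_{R/2}$, $m_1=\inf_Du$ and $m_2=\inf_Dv$. Since $K(x-y)\ge cR^{2-N}$ for $x,y\in D$,
\[
m_1\ge cR^{2-N}\int_Df\ge cR^{2+a}m_2^p,\qquad m_2\ge cR^{2-N}\int_Dg\ge cR^{2+b}m_1^q .
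\]
As $pq>1$, we get $m_1\le CR^{-\alpha}$ and $m_2\le CR^{-\beta}$. This proves the bounds for $f$ and $g$ in \eqref{mass}. Letting $R\to\infty$ shows that the additive constants vanish. Finally, for every $y\in\R^N$,
\[
R^{-N}\int_DK(x-y)\,dx\le C(R+|y|)^{2-N}\le C\inf_{x\in D}K(x-y).
\]
With \eqref{newton}, this gives $\int_Du\le CR^Nm_1$ and $\int_Dv\le CR^Nm_2$, and \eqref{mass} follows. \qed

\end{document}
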